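\documentclass{amsart}
\usepackage{amsmath,amsfonts,amssymb,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}

\newcommand{\bb}[1]{\mathbb{#1}}
\newcommand{\cl}[1]{\mathcal{#1}}
\newcommand{\tr}{\operatorname{tr}}

\begin{document}

\title{Popa's set of relative dimensions via correlation functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine which scalars are conditional expectations of projections for every extremal subfactor of finite index greater than 4, and in particular for every irreducible one. This settles, for these subfactors, a problem left open by Popa in 1989. The proof minimizes a correlation function, modelled on the one that Dykema, Paulsen and Prakash attached to a graph.
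\end{abstract}

\maketitle

\section{Introduction}
Let $N\subseteq M$ be an inclusion of II$_1$ factors of finite index, and put $\lambda=[M:N]^{-1}$. Write $\tau$ for the trace of $M$ and $E:M\to N$ for the trace-preserving conditional expectation. Some projections of $M$ are completely uncorrelated with $N$, in the sense that their expectation is a scalar. The Jones projections \cite{Jo}, whose expectation is $\lambda1$, are the best known examples. Popa \cite{Po89} introduced the set of all such scalars,
\[
\Lambda(M,N)=\{\alpha\in[0,1]: E(p)=\alpha1\text{ for some projection }p\in M\},
\]
as an invariant of the inclusion. Its elements are called {\it relative dimensions}.

Popa computed $\Lambda(M,N)$ when the index is less than 4, and also for locally trivial inclusions. For index greater than 4, let $t<\frac12$ be the solution of $t(1-t)=\lambda$. He showed that the part of $\Lambda(M,N)$ below $t$ is an explicit sequence increasing to $t$, and that the part above $1-t$ is its mirror image. The part lying in $(t,1-t)$ was left open, even for irreducible subfactors.

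A parallel problem is completely understood. For the inclusion $N\subseteq N\otimes\bb C^n$, a projection with scalar expectation is an $n$-tuple of projections whose sum is a scalar. Kruglyak, Rabanovich and Samo\u\i lenko \cite{KRS} found all scalars that are sums of $n$ projections on a Hilbert space. After division by $n$, their answer for $n\ge5$ consists of Popa's two sequences for $\lambda=1/n$, together with the whole interval $[t,1-t]$. Dykema, Paulsen and Prakash \cite{DPP} used this interval to show that a set of quantum correlations is not closed, and Ozawa \cite[Appendix]{MR} realized its points in the hyperfinite II$_1$ factor. These results transfer to subfactors containing a suitable commuting square built from $\bb C\subseteq\bb C^n$, and we claim no novelty for such examples. They do not apply to a general subfactor, whose index need not be an integer and whose standard invariant may consist of the Temperley--Lieb algebras alone.

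Here we prove that $[t,1-t]\subseteq\Lambda(M,N)$ for every extremal subfactor of finite index greater than 4. This determines $\Lambda(M,N)$ for these subfactors and shows that it depends only on the index. No amenability or hyperfiniteness is assumed. Extremality cannot be omitted, and we do not determine $\Lambda(M,N)$ for general non-extremal inclusions.

Our tool is the following function. For $0\le\alpha\le1$, set
\begin{equation}\label{f-def}
f(\alpha)=\inf\big\{\tau(E(p)^2): p\in M\text{ is a projection},\ \tau(p)=\alpha\big\}.
\end{equation}
We call $f$ the {\it subfactor correlation function}. For $N\subseteq N\otimes\bb C^n$ and $p=(p_1,\ldots,p_n)$, we have $n^2\tau(E(p)^2)=n\alpha+\sum_{v\ne w}\tau(p_vp_w)$. The last sum is the quantity minimized in \cite{DPP} for the complete graph. Since $\tau(E(p)^2)=\alpha^2+\|E(p)-\alpha1\|_2^2$ whenever $\tau(p)=\alpha$, the function is tied to Popa's problem as follows.

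\begin{prop}\label{relevance}
We have $f(\alpha)\ge\alpha^2$ for all $\alpha$. Moreover, $\alpha\in\Lambda(M,N)$ if and only if $f(\alpha)=\alpha^2$ and the infimum in \eqref{f-def} is attained.
\end{prop}

The idea that we take from \cite[Section 3]{DPP} is to rotate a minimizer by unitaries. This forces a commutation relation, and so produces projections with scalar sum on each central summand. We carry the variation to second order. If $E(p)$ is not scalar, the second variation says that $E$ is bounded below on a certain corner of $M$. A dimension count then shows that this is impossible when $\alpha(1-\alpha)>\lambda$.

Counts of this kind are familiar in finite dimensions, from the Morse theory of moment maps \cite{Ki} and from general representations of quivers \cite{Sc}. Here the dimensions are measured by the trace of Popa's symmetric enveloping algebra \cite{Po94,Po99}. Minimizers need not exist a priori, so we obtain a substitute from the variational principle of Borwein and Preiss \cite{BP}. It yields exact solutions in $M$ itself, and shows that every approximate solution is close to an exact one.

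\section{Preliminaries}
Throughout, $N\subseteq M$ is an inclusion of II$_1$ factors with $4<[M:N]<\infty$, and $\lambda$, $t$, $\tau$, $E$ are as above. We write $\|x\|_2=\tau(x^*x)^{1/2}$ and $p^\perp=1-p$. The positive part of a self-adjoint $x$ is $x_+$, and $1_S(x)$ is its spectral projection for a set $S$. Since $x_+$ is the nearest point to $x$ in the positive cone of $L^2(M)$, we have
\begin{equation}\label{lip}
\|x_+-y_+\|_2\le\|x-y\|_2 .
\end{equation}

We recall some facts from \cite{Jo,PP}. Let $L_x$ and $R_x$ denote left and right multiplication by $x\in M$ on $L^2(M)$, and let $e$ be the projection onto $L^2(N)$. Identify $M$ with $L_M$. The {\it basic construction} $M_1$ is the linear span of $MeM$. It is a II$_1$ factor, it commutes with $R_N$, and $[M_1:M]=[M:N]$. The projection $e$ commutes with $N$, we have $exe=E(x)e$ for $x\in M$, and the trace-preserving expectation $E_M:M_1\to M$ satisfies $E_M(e)=\lambda1$.

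If $q\in N$ is a nonzero projection, then $qNq\subseteq qMq$ has the same index as $N\subseteq M$, and its expectation is the restriction of $E$. For a free ultrafilter $\omega$ on $\bb N$, the tracial ultrapowers $N^\omega\subseteq M^\omega$ also have the same index, and their expectation is computed coordinatewise.

\begin{defn}
The inclusion $N\subseteq M$ is {\it extremal} if the normalized traces of $M$ and of the commutant $N'\subseteq B(L^2(M))$ agree on $N'\cap M$.
\end{defn}

Irreducible inclusions, that is, those with $N'\cap M=\bb C1$, are extremal. If $N\subseteq M$ is extremal, then so is $qNq\subseteq qMq$ for every nonzero projection $q\in N$.

\begin{defn}
Let $\alpha_0=0$ and $\alpha_{k+1}=\lambda/(1-\alpha_k)$. This sequence increases strictly to $t$. Put
\[
\Sigma_\lambda=\{\alpha_k:k\ge0\}\cup[t,1-t]\cup\{1-\alpha_k:k\ge0\}.
\]
The components of $[0,1]\setminus\Sigma_\lambda$ are called {\it gaps}. Let $g_\lambda$ be the continuous function on $[0,1]$ that equals $\alpha^2$ on $\Sigma_\lambda$ and is affine on each gap. It is convex.
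\end{defn}

We use two theorems of Popa.

\begin{thm}[Popa, \cite{Po89}]\label{popa-discrete}
We have $\Lambda(M,N)\cap[0,t)=\{\alpha_k:k\ge0\}$.
\end{thm}

\begin{remark}\label{endpoint}
Replacing $p$ by $p^\perp$ shows that $\Lambda(M,N)$ is invariant under $\alpha\mapsto1-\alpha$. It is also known that $t\in\Lambda(M,N)$. Indeed, let $e_0\in M$ and $e_1,e_2,\ldots\in N$ be the Jones projections of a tunnel for $N\subseteq M$. Let $R$ be the factor generated by all of them, and $R_\lambda$ the factor generated by $e_1,e_2,\ldots$. Then $E(R)=R_\lambda$. By \cite[Section 5]{PP}, there is a projection $z\in R_\lambda'\cap R$ of trace $t$. The element $E(z)$ is central in $R_\lambda$, so $E(z)=t1$.
\end{remark}

\begin{thm}[Popa, \cite{Po94}, {\cite[Section 1]{Po99}}]\label{popa-trace}
If $N\subseteq M$ is extremal, then the $C^*$-algebra $\cl C\subseteq B(L^2(M))$ generated by $L_M$, $R_M$ and $e$ has a tracial state.
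\end{thm}

The next two lemmas are versions of results of Davis and Kahan \cite{DK} and of Borwein and Preiss \cite{BP}. We include their short proofs.

\begin{lemma}\label{DK}
Let $h,k\in M$ be self-adjoint, let $s\in\bb R$ and let $\sigma>0$. If $P=1_{(-\infty,s-\sigma]}(h)$ and $Q=1_{(s,\infty)}(k)$, then $\|PQ\|\le\|h-k\|/\sigma$.
\end{lemma}

\begin{proof}
For $r\ge0$ we have $\|P\exp(rh)\|\,\|\exp(-rk)Q\|\le\exp(-r\sigma)$. Hence the function $T(r)=P\exp(rh)\exp(-rk)Q$ tends to $0$ as $r\to\infty$. Its derivative is $P\exp(rh)(h-k)\exp(-rk)Q$, which has norm at most $\exp(-r\sigma)\|h-k\|$. Integrating over $[0,\infty)$ bounds $T(0)=PQ$.
\end{proof}

\begin{lemma}\label{BP}
Let $X$ be the set of projections in $M$ of a fixed trace $\alpha$, and let $\Psi:X\to[0,\infty)$ be continuous for $\|\cdot\|_2$. Let $p_0\in X$ and $\varepsilon>0$. Then there exist $p\in X$ and $v\in M$, with $0\le v\le1$, such that $p$ minimizes
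\[
q\mapsto\Psi(q)-2\varepsilon\,\tau(vq)
\]
over $X$, and $\varepsilon\|p-p_0\|_2^2\le2\Psi(p_0)$.
\end{lemma}

\begin{proof}
Given $p_0,\ldots,p_n$, put $\Psi_n(q)=\Psi(q)+\varepsilon\sum_{j=0}^n2^{-j-1}\|q-p_j\|_2^2$, and choose $p_{n+1}\in X$ with
\[
\Psi_n(p_{n+1})\le\min\big\{\Psi_n(p_n),\ \inf\Psi_n+8^{-n}\big\}.
\]
The numbers $c_n=\Psi_n(p_n)$ are nonincreasing, because $c_{n+1}=\Psi_n(p_{n+1})$. For $m>n$,
\[
\inf\Psi_n+\varepsilon2^{-n-2}\|p_m-p_{n+1}\|_2^2\le\Psi_{n+1}(p_m)\le c_m\le c_{n+1}\le\inf\Psi_n+8^{-n}.
\]
So $(p_n)$ is Cauchy. Since $X$ is complete for $\|\cdot\|_2$, it has a limit $p\in X$.

The functions $\Psi_n$ increase uniformly to a continuous function $\Psi_\infty$, and
\[
\Psi_\infty(p)=\lim_n c_n\le\inf\Psi_\infty .
\]
Now $\|q-p_j\|_2^2=2\alpha-2\tau(p_jq)$. Thus $\Psi_\infty(q)=\Psi(q)-2\varepsilon\tau(vq)+2\varepsilon\alpha$, where $v=\sum_j2^{-j-1}p_j$. Finally, $\frac\varepsilon2\|p-p_0\|_2^2\le\Psi_\infty(p)\le c_0=\Psi(p_0)$.
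\end{proof}

\section{Basic Properties of the Subfactor Correlation Function}
Nothing in this section requires extremality. We first record the two variations at a minimizer. Part (1) is the analogue of the commutation relation in \cite{DPP}.

\begin{prop}\label{variation}
Let $p\in M$ be a projection, let $k\in M$ be self-adjoint and let $\kappa>0$. Suppose that
\begin{equation}\label{min-hyp}
\tau\big(k(q-p)\big)+\frac\kappa2\,\|E(q-p)\|_2^2\ge0
\end{equation}
for all projections $q\in M$ with $\tau(q)=\tau(p)$. Then
\begin{enumerate}
\item $kp=pk$,
\item $\tau\big(k(xx^*-x^*x)\big)\le2\kappa\,\|E(x)\|_2^2$ for all $x\in pMp^\perp$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $x\in pMp^\perp$, put $y=x^*-x$, and for real $s$ let $q_s=\exp(sy)\,p\exp(-sy)$. We have $[y,p]=x+x^*$ and $[y,[y,p]]=2(x^*x-xx^*)$. Therefore, in operator norm,
\[
q_s-p=s(x+x^*)+s^2(x^*x-xx^*)+O(s^3).
\]
Substitute this in \eqref{min-hyp}. The coefficient of $s$ must vanish, so $\operatorname{Re}\tau(kx)=0$. Taking $x=pkp^\perp$ gives $pkp^\perp=0$, which is (1). The coefficient of $s^2$ must be nonnegative, so
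\[
\tau\big(k(xx^*-x^*x)\big)\le\frac\kappa2\,\|E(x+x^*)\|_2^2\le2\kappa\,\|E(x)\|_2^2.\qedhere
\]
\end{proof}

The following lemma is Popa's argument from \cite{Po89}, run with an interval in place of a point. It corresponds to the reflection functors of \cite{KRS}.

\begin{lemma}\label{gap}
There is no projection $p\in M$ such that the spectrum of $E(p)$ is contained in a single gap.
\end{lemma}

\begin{proof}
By passing to $p^\perp$, it is enough to treat the gaps $(\alpha_k,\alpha_{k+1})$. We use induction on $k$, for all inclusions of index $\lambda^{-1}$ at once.

Suppose that $b=E(p)$ has spectrum in $(\alpha_k,\alpha_{k+1})$. Then $b$ is invertible, and $w=peb^{-1/2}\in M_1$ satisfies $w^*w=e$. So $ww^*=pb^{-1}ep$ is a projection under $p$. The projection $p'=p-ww^*$ belongs to $pM_1p$, and
\[
E_M(p')=p(1-\lambda b^{-1})p .
\]
If $k=0$, then $1-\lambda b^{-1}$ is negative and invertible, which contradicts $E_M(p')\ge0$. If $k\ge1$, then $1-\lambda b^{-1}$ has spectrum in $(\alpha_{k-1},\alpha_k)$, and so does its compression to $p$. This contradicts the induction hypothesis for $pMp\subseteq pM_1p$.
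\end{proof}

\begin{prop}\label{lower}
We have $f(\alpha)\ge g_\lambda(\alpha)$ for all $\alpha\in[0,1]$.
\end{prop}

\begin{proof}
Every projection of trace $\alpha$ in $M^\omega$ lifts to a sequence of projections of trace $\alpha$ in $M$. Hence $N^\omega\subseteq M^\omega$ has the same correlation function as $N\subseteq M$. A minimizing sequence in $M$ gives a projection $p\in M^\omega$ at which the infimum is attained. Put $b=E(p)$. For every projection $q\in M^\omega$ of trace $\alpha$,
\[
0\le\tau(E(q)^2)-\tau(b^2)=2\tau\big(b(q-p)\big)+\|E(q-p)\|_2^2 .
\]
By Proposition~\ref{variation}(1), $p$ commutes with $b$.

Suppose that the spectrum of $b$ meets a gap. Then some compact subinterval of that gap has a nonzero spectral projection $r\in N^\omega$. The projection $pr\in rM^\omega r$ has expectation $br$, contrary to Lemma~\ref{gap}. So the spectrum of $b$ lies in $\Sigma_\lambda$, and Jensen's inequality gives
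\[
f(\alpha)=\tau(b^2)=\tau(g_\lambda(b))\ge g_\lambda(\tau(b))=g_\lambda(\alpha).\qedhere
\]
\end{proof}

\section{Extremal Subfactors}
In this section we show that the bound of Proposition~\ref{lower} is attained for extremal subfactors. Extremality enters only through the following dimension count.

\begin{prop}\label{count}
Let $N\subseteq M$ be extremal. Let $r_1,r_2\in M$ and $q_1,q_2\in N$ be projections, and suppose that for some $c>0$,
\[
\|q_1E(x)q_2\|_2\ge c\,\|x\|_2\qquad\text{for all }x\in r_1Mr_2 .
\]
Then $\tau(r_1)\tau(r_2)\le\lambda\,\tau(q_1)\tau(q_2)$.
\end{prop}

\begin{proof}
Let $\tr$ be a tracial state on the algebra $\cl C$ of Theorem~\ref{popa-trace}. Suppose that $\cl P\subseteq\cl C$ is a II$_1$ factor containing the identity, and that $z\in\cl C$ commutes with $\cl P$. Then $a\mapsto\tr(az)$ is a bounded trace on $\cl P$. By Dixmier's averaging theorem, $\tr(az)=\tau_{\cl P}(a)\tr(z)$ for all $a\in\cl P$.

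Taking $\cl P=R_M$ and $z=1$ gives $\tr(R_y)=\tau(y)$ for $y\in M$. Now consider the projections
\[
\Pi=L_{r_1}R_{r_2},\qquad F=eL_{q_1}R_{q_2}.
\]
Taking $(\cl P,z)=(L_M,R_{r_2})$, and then $(\cl P,z)=(M_1,R_{q_2})$, gives
\[
\tr(\Pi)=\tau(r_1)\tau(r_2),\qquad \tr(F)=\lambda\,\tau(q_1)\tau(q_2).
\]

Since $r_1Mr_2$ is dense in the range of $\Pi$, the hypothesis says that $\Pi F\Pi\ge c^2\Pi$. We may assume that $\Pi\ne0$. Then $\Pi F\Pi$ is invertible in $\Pi\,\cl C\,\Pi$, and $w=F\Pi(\Pi F\Pi)^{-1/2}$ belongs to $\cl C$. It satisfies $w^*w=\Pi$ and $ww^*\le F$. Hence $\tr(\Pi)\le\tr(F)$.
\end{proof}

The main argument works equally well when the prescribed expectation is not a scalar, so we give it in that form.

\begin{thm}\label{main}
Let $N\subseteq M$ be extremal, and let $0<\beta\le\gamma<1$ satisfy $\beta(1-\gamma)>\lambda$. If $b\in N$ and $\beta1\le b\le\gamma1$, then there is a projection $p\in M$ with $E(p)=b$.

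Moreover, given any projection $p_0\in M$ with $\tau(p_0)=\tau(b)$, we can choose $p$ so that
\[
\|p-p_0\|_2\le C\,\|E(p_0)-b\|_2^{1/4},
\]
where $C$ depends only on $\lambda$, $\beta$ and $\gamma$.
\end{thm}

\begin{proof}
Choose $\sigma>0$ so small that $5\sigma<\min\{\sqrt\beta,\sqrt{1-\gamma}\}$ and
\begin{equation}\label{sigma}
\big(\sqrt\beta-5\sigma\big)\big(\sqrt{1-\gamma}-5\sigma\big)>\sqrt\lambda\,(1+5\sigma)^2 .
\end{equation}
Let $X$ be the set of projections of trace $\tau(b)$, and let $p_0\in X$. Apply Lemma~\ref{BP} with
\[
\Psi(q)=\|E(q)-b\|_2^{1/2},\qquad\varepsilon=\sigma/32 .
\]
We obtain $p$ and $v$, and $p$ satisfies the stated estimate with $C=8/\sqrt\sigma$. It remains to prove that $\eta=\|E(p)-b\|_2$ is zero.

Suppose that $\eta>0$. Note that $\eta\le1$. Put
\[
h=\eta^{-1}\big(E(p)-b\big)\in N,\qquad k=h-4\varepsilon\sqrt\eta\;v\in M .
\]
Then
\begin{equation}\label{hk}
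\tau(h)=0,\qquad\|h\|_2=1,\qquad\|k-h\|\le\frac{\sigma\sqrt\eta}8\le\sigma .
\end{equation}

We first check the hypothesis of Proposition~\ref{variation}. For $q\in X$,
\[
\Psi(q)^4=\eta^2+2\eta\,\tau\big(h(q-p)\big)+\|E(q-p)\|_2^2 .
\]
The function $s\mapsto s^{1/4}$ lies below its tangent line at $\eta^2$. By the minimality of $p$,
\begin{align*}
0&\le\Psi(q)-\Psi(p)-2\varepsilon\,\tau\big(v(q-p)\big)\\
&\le\tfrac14\eta^{-3/2}\Big(2\eta\,\tau\big(h(q-p)\big)+\|E(q-p)\|_2^2\Big)-2\varepsilon\,\tau\big(v(q-p)\big).
\end{align*}
Multiplying by $2\sqrt\eta$ gives \eqref{min-hyp} with $\kappa=1/\eta$. Thus $p$ commutes with $k$, and
\begin{equation}\label{second}
\tau\big(k(xx^*-x^*x)\big)\le\frac2\eta\,\|E(x)\|_2^2\qquad\text{for all }x\in pMp^\perp .
\end{equation}

Next we apply the dimension count. Fix real numbers $s,s'$ with $s-s'\ge\frac14$, and consider the projections
\begin{align*}
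r_1&=p\,1_{(s,\infty)}(k), & q_1&=1_{(s-\sigma,\infty)}(h),\\
r_2&=p^\perp1_{(-\infty,s')}(k), & q_2&=1_{(-\infty,s'+\sigma)}(h).
\end{align*}
Let $x\in r_1Mr_2$. Then $\tau(kxx^*)\ge s\|x\|_2^2$ and $\tau(kx^*x)\le s'\|x\|_2^2$. So \eqref{second} gives
\[
\|E(x)\|_2\ge\sqrt{\eta/8}\;\|x\|_2 .
\]
Lemma~\ref{DK}, applied to $(h,k)$ and to $(-h,-k)$, together with \eqref{hk}, shows that $\|q_1^\perp r_1\|$ and $\|r_2q_2^\perp\|$ are at most $\sqrt\eta/8$. Since $q_1,q_2\in N$, it follows that
\[
\|E(x)-q_1E(x)q_2\|_2\le\|x-q_1xq_2\|_2\le\|q_1^\perp x\|_2+\|xq_2^\perp\|_2\le\frac{\sqrt\eta}4\,\|x\|_2 .
\]
As $1/\sqrt8>1/4$, the hypothesis of Proposition~\ref{count} holds. Therefore
\begin{multline}\label{levels}
\tau\big(p\,1_{(s,\infty)}(k)\big)\,\tau\big(p^\perp1_{(-\infty,s')}(k)\big)\\
\le\lambda\,\tau\big(1_{(s-\sigma,\infty)}(h)\big)\,\tau\big(1_{(-\infty,s'+\sigma)}(h)\big)
\end{multline}
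whenever $s-s'\ge\frac14$.

We now choose numbers $a,a'$ with $a-a'=\frac14$ such that
\begin{equation}\label{AB}
A:=\|(h-a)_+\|_2\ge\tfrac15,\qquad B:=\|(a'-h)_+\|_2\ge\tfrac15 .
\end{equation}
If $\|h_+\|_2\ge1/\sqrt2$, take $a=\frac12$ and $a'=\frac14$. Then $A\ge\frac1{\sqrt2}-\frac12>\frac15$ by \eqref{lip}, and $B\ge\tau(a'-h)=\frac14$. Otherwise $\|(-h)_+\|_2\ge1/\sqrt2$, and the symmetric choice $a=-\frac14$, $a'=-\frac12$ works.

Multiply \eqref{levels} by $4(s-a)(a'-s')$ and integrate over $s>a$ and $s'<a'$. Using $\int_a^\infty2(s-a)1_{(s,\infty)}(y)\,ds=(y-a)_+^2$ and taking square roots, we get
\begin{equation}\label{integrated}
\begin{aligned}
\|p(k-a)_+\|_2\,\|p^\perp(a'-k)_+\|_2
&\le\sqrt\lambda\,\|(h+\sigma-a)_+\|_2\,\|(a'+\sigma-h)_+\|_2\\
&\le\sqrt\lambda\,(A+\sigma)(B+\sigma)\\
&\le\sqrt\lambda\,(1+5\sigma)^2AB .
\end{aligned}
\end{equation}

Finally, we bound the left side from below. If $\varphi$ is a nondecreasing continuous function, then $\tau(h\varphi(h))=\tau\big(h(\varphi(h)-\varphi(0))\big)\ge0$, because $\tau(h)=0$. For a nonincreasing function the inequality is reversed. Since $E(p)=b+\eta h$ and $h\in N$, this gives
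\begin{align*}
\|p(h-a)_+\|_2^2&=\tau\big((b+\eta h)(h-a)_+^2\big)\ge\beta A^2,\\
\|p^\perp(a'-h)_+\|_2^2&=\tau\big((1-b-\eta h)(a'-h)_+^2\big)\ge(1-\gamma)B^2 .
\end{align*}
By \eqref{lip} and \eqref{hk}, replacing $h$ by $k$ changes each of these two norms by at most $\sigma$. With \eqref{AB}, we obtain
\[
\|p(k-a)_+\|_2\ge\big(\sqrt\beta-5\sigma\big)A,\qquad
\|p^\perp(a'-k)_+\|_2\ge\big(\sqrt{1-\gamma}-5\sigma\big)B .
\]
Substituting in \eqref{integrated} and cancelling $AB$ contradicts \eqref{sigma}. Hence $\eta=0$.
\end{proof}

\begin{thm}\label{Lambda}
If $N\subseteq M$ is an extremal inclusion of II$_1$ factors with $4<[M:N]<\infty$, then
\[
\Lambda(M,N)=\{\alpha_k:k\ge0\}\cup[t,1-t]\cup\{1-\alpha_k:k\ge0\}.
\]
In particular, this holds for every irreducible subfactor of finite index greater than $4$.
\end{thm}

\begin{proof}
If $t<\alpha<1-t$, then $\alpha(1-\alpha)>\lambda$. Theorem~\ref{main}, with $\beta=\gamma=\alpha$ and $b=\alpha1$, shows that $\alpha\in\Lambda(M,N)$. All other values of $\alpha$ are covered by Theorem~\ref{popa-discrete} and Remark~\ref{endpoint}.
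\end{proof}

\begin{cor}
If $N\subseteq M$ is extremal, then $f=g_\lambda$, and the infimum in \eqref{f-def} is attained for every $\alpha\in[0,1]$.
\end{cor}

\begin{proof}
For $\alpha\in\Sigma_\lambda$, use Theorem~\ref{Lambda} and Proposition~\ref{relevance}. Otherwise, write $\alpha=s\alpha'+(1-s)\alpha''$, where $\alpha',\alpha''$ are the endpoints of the gap containing $\alpha$ and $0<s<1$. Choose a projection $q\in N$ of trace $s$. Applying Theorem~\ref{Lambda} in the corners determined by $q$ and $q^\perp$, we obtain a projection $p\in M$ with $E(p)=\alpha'q+\alpha''q^\perp$. Then $\tau(p)=\alpha$ and $\tau(E(p)^2)=g_\lambda(\alpha)$. Proposition~\ref{lower} shows that $p$ is a minimizer.
\end{proof}

\begin{remark}
The locally trivial inclusions treated in \cite{Po89} show that extremality is needed. Suppose that $z\in N'\cap M$ is a projection of trace $t$ with $zMz=Nz$ and $z^\perp Mz^\perp=Nz^\perp$. The index is then $\frac1t+\frac1{1-t}=\lambda^{-1}$. For a projection $p\in M$, write $zpz=cz$ and $z^\perp pz^\perp=dz^\perp$, where $c,d\in N$ are positive contractions. Then $E(p)=tc+(1-t)d$.

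If $E(p)=\alpha1$ with $t<\alpha<1-t$, then the spectrum of $d$ lies in $(0,1)$. Consequently $z^\perp pzpz^\perp=(d-d^2)z^\perp$ is invertible in $z^\perp Mz^\perp$. This makes $z^\perp$ subequivalent to $z$, which is impossible since $t<\frac12$. So for these inclusions $\Lambda(M,N)$ misses all of $(t,1-t)$.
\end{remark}

\section{Projections and unitaries with prescribed expectation}
Theorem~\ref{main} also gives a version of Theorem~\ref{Lambda} for operators, in which the only hypothesis concerns the spectrum.

\begin{thm}\label{operators}
Let $N\subseteq M$ be extremal. Every self-adjoint $b\in N$ with spectrum in $\Sigma_\lambda$ is the conditional expectation of a projection in $M$.
\end{thm}

\begin{proof}
Partition $\Sigma_\lambda$ into countably many Borel sets $S_j$, each of which is either a single point or is contained in an interval $[\beta_j,\gamma_j]$ with $\beta_j(1-\gamma_j)>\lambda$. This is possible because $\alpha(1-\alpha)>\lambda$ on $(t,1-t)$ and the rest of $\Sigma_\lambda$ is countable.

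Put $q_j=1_{S_j}(b)\in N$. Whenever $q_j\ne0$, apply Theorem~\ref{Lambda} or Theorem~\ref{main} to the extremal inclusion $q_jNq_j\subseteq q_jMq_j$. This gives a projection $p_j\le q_j$ with $E(p_j)=bq_j$. The $p_j$ are mutually orthogonal and $E$ is normal, so $p=\sum_jp_j$ is a projection with $E(p)=b$.
\end{proof}

\begin{cor}
Let $N\subseteq M$ be extremal, and let $c\in N$ satisfy $\|c\|\le\sqrt{1-4\lambda}$. Then $c=E(u)$ for some unitary $u\in M$. If $c$ is self-adjoint, then $u$ can be chosen self-adjoint. In particular, $M$ contains a self-adjoint unitary orthogonal to $N$.
\end{cor}

\begin{proof}
Note that $\sqrt{1-4\lambda}=1-2t$. If $c$ is self-adjoint, then $b=\frac12(1+c)$ has spectrum in $[t,1-t]$. Theorem~\ref{operators} gives a projection $p$ with $E(p)=b$, and we take $u=2p-1$. In general, since $N$ is finite, we can write $c=w|c|$ with $w\in N$ unitary. If $u_0\in M$ is a unitary with $E(u_0)=|c|$, then $u=wu_0$ has expectation $c$.
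\end{proof}

For self-adjoint unitaries the radius $\sqrt{1-4\lambda}$ is best possible. There are gaps arbitrarily close to $t$, and by Lemma~\ref{gap}, no scalar $2\alpha-1$ with $\alpha$ in a gap is the expectation of a self-adjoint unitary.

\end{document}
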